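# The front of a multidimensional branching random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a supercritical branching random walk in $\mathbb R^d$ or $\mathbb Z^d$, $d\ge2$, with no symmetry assumption. We prove a limit theorem for the probability that it avoids a general space-time target near its front. From this we deduce convergence of the extremal point process, limit laws for the maximal displacement in smooth norms, the limit law of first passage times, and a Wiener-type test for space-time sets. In particular, the tightness theorems of Bezborodov–Gantert and Blanchet–Zhang become limit theorems. We also show that the integrability threshold of Graham, Mytnik and Ryzhik for the derivative martingale is sharp.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and $G=\mathbb R^d$ or $\mathbb Z^d$. Start with one particle at $0$. In each generation, every particle is replaced by an independent copy of a finite point process on $G$, translated to its position. Particle $u$ has generation $|u|$, position $X_u$ and ancestors $u_0,\dots,u_{|u|}=u$. Put
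$$\Lambda(\lambda)=\log E\sum_{|u|=1}e^{\lambda\cdot X_u},\qquad \mathsf v_\lambda=\nabla\Lambda(\lambda),\qquad \Gamma_\lambda=\nabla^2\Lambda(\lambda),\qquad \sigma_\lambda^2=\lambda\cdot\Gamma_\lambda\lambda .$$
Let $\Sigma$ be the set of interior points $\lambda$ of $\{\Lambda<\infty\}$ with $\lambda\cdot \mathsf v_\lambda=\Lambda(\lambda)$. We assume throughout:

* **(A1)** $0<\Lambda(0)<\infty$, and every half-line from $0$ meets $\Sigma$.
* **(A2)** $|E\sum_{|u|=1}e^{it\cdot X_u}|<e^{\Lambda(0)}$ whenever $x\mapsto e^{it\cdot x}$ is nonconstant on $G$.
* **(A3)** $\sup_{\lambda\in\Sigma}E\big(\sum_{|u|=1}e^{\lambda\cdot X_u}\big)^{1+\varepsilon}<\infty$ for some $\varepsilon>0$.

These conditions hold for branching Brownian motion (BBM) at integer times. They also hold under the hypotheses of Bezborodov and Gantert [BG]; for (A3), use $(\sum_1^k x_i)^{1+\varepsilon}\le k\sum_1^k x_i^{1+\varepsilon}$.

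We work in space-time $\mathbb X=\mathbb Z\times G$, with Haar measure $dy$, and put $Y_u=(|u|,X_u)$. For $y=(n,x)$ define
$$V_\lambda(y)=n\Lambda(\lambda)-\lambda\cdot x,\qquad H(y)=\min_{\lambda\in\Sigma}V_\lambda(y),$$
and let $\lambda(y)$ be a measurably chosen minimiser. The set $\mathcal K=\{x\in\mathbb R^d:H(1,x)\ge0\}$ is Biggins' limit shape [Bi]. Thus $H$ measures depth behind the boundary of $n\mathcal K$. For $n\ge1$ define the weight
$$w(y)=n^{-p}e^{H(y)},\qquad p=\frac{d+2}2,\qquad w(A)=\int_Aw .$$

For each $\lambda\in\Sigma$, the process $V_\lambda(Y_u)$ is a one-dimensional branching random walk in the boundary case. Put
$$Z_n(\lambda)=\sum_{|u|=n}V_\lambda(Y_u)^+e^{-V_\lambda(Y_u)},\qquad Z(\lambda)=\liminf_n Z_n(\lambda).$$
We use two known facts for each fixed $\lambda$. Their moment hypotheses follow from (A1) and (A3).

* **(F1)** ([BK], [A, Appendix A], [Shi].) Almost surely, $\min_{|u|=n}V_\lambda(Y_u)\to\infty$ and $Z_n(\lambda)\to Z(\lambda)<\infty$. The limit is positive on survival. For each $B\geq 0$, the sums $Z_n(\lambda)$ restricted to particles with $\min_kV_\lambda(Y_{u_k})\ge-B$ are uniformly integrable.
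* **(F2)** ([A], [Mad].) Suppose the projection on $\lambda$ is non-lattice. Then $\sum_{|u|=n}\delta_{V_\lambda(Y_u)-\frac32\log n}$ converges in law, together with its least point. The limit is a Cox process of intensity $c_\lambda Z(\lambda)e^hdh$, $c_\lambda>0$, decorated by independent copies of a point process $\mathcal D_\lambda$. We normalise $\mathcal D_\lambda$ to have least point $0$.

The non-lattice condition always holds if $G=\mathbb R^d$. If $G=\mathbb Z^d$, it fails only in the countably many rational directions.

### 1.2 Previous work

For BBM, Mallein [Mal] proved tightness of the centred maximal norm. Kim, Lubetzky and Zeitouni [KLZ] proved its convergence in law, and the extremal process was found in [BKLMZ], building on [SBM]. These convergence proofs use that the norm of Brownian motion is a Bessel process. Graham, Mytnik and Ryzhik [GMR] proved an integral test for the maximal norm of BBM. They also showed that $Z\notin L^{(d-1)/(d-2)}$, and asked whether this exponent is sharp.

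For branching random walks, the best results I know stop at tightness. Bezborodov and Gantert [BG] proved tightness of the maximal Euclidean norm under radial symmetry. Blanchet and Zhang [BZ], improving on [BCMZ], proved tightness of the first passage time to a distant ball and asked for its limit law.

For the related Fisher–KPP equations, the front is located up to $o(1)$ in the isotropic case [RRR]. It is located up to $O(1)$ in periodic media [Sha] and along the axes of $\mathbb Z^d$ [Hu2].

### 1.3 The main theorem

A *cell* is a set $Q=\{n\}\times((z+[0,1)^d)\cap G)$ with $z\in\mathbb Z^d$. Let $f_N:\mathbb X\to[0,1]$ be measurable, and let $A_N$ be the union of the cells on which $f_N\not\equiv0$. We call $(f_N)$ *admissible with mass $L$* if:

1. $A_N\subset\{n\ge n_N\}$ with $n_N\to\infty$, and $w(A_N)\le L$ for large $N$;
2. $\lim_{\delta\to0}\limsup_N\int w\operatorname{osc}_\delta f_N=0$, where $\operatorname{osc}_\delta f(y)$ is the oscillation of $f$ on the spatial $\delta$-ball around $y$.

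Condition 2 is automatic on $\mathbb Z^d$.

Order the particles by generation and then lexicographically, and denote this well-order by $\prec$. For $r\ge1$ set
$$\kappa^r_\lambda(f)=\beta_\lambda f(0)\,E\sum_{|u|=r}V_\lambda(Y_u)^-e^{-V_\lambda(Y_u)}\prod_{u'\prec u}\big(1-f(Y_{u'}-Y_u)\big),\qquad \beta_\lambda=\frac{2}{\sigma_\lambda^2\sqrt{(2\pi)^d\det\Gamma_\lambda}} .$$
Let $\mu_N^r$ be the image on $\Sigma$, under $y\mapsto\lambda(y)$, of the measure $\kappa^r_{\lambda(y)}(f_N(y+\cdot))\,w(y)\,dy$. It involves only $r$ generations of the walk.

**Theorem 1.** Let $(f_N)$ be admissible with mass $L$. Suppose that $\mu_N^r\to\mu^r$ weakly for each $r$, as is always true along a subsequence.

(a) There is a finite measure $\mu$ on $\Sigma$ with $\|\mu^r-\mu\|_{TV}\le\epsilon_rL$. Here $\epsilon_r\to0$ depends only on the reproduction law.

(b) For every event $F$ determined by the branching random walk,
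$$E\Big[\prod_u(1-f_N(Y_u));F\Big]\longrightarrow E\Big[\exp\Big(-\int_\Sigma Z\,d\mu\Big);F\Big].$$

(c) Suppose that $\int f_Nw\ge\eta L$ for large $N$, and that the image of $w\,dy|_{A_N}$ on $\Sigma$ concentrates at a point $\lambda_0$. Then $\mu\ge c_\eta L\,\delta_{\lambda_0}$, where $c_\eta>0$ depends only on $\eta>0$ and the reproduction law.

### 1.4 Consequences

The map $\lambda\mapsto\mathsf v_\lambda$ is a diffeomorphism of $\Sigma$ onto $\partial\mathcal K$. With $dS$ the surface measure on $\partial\mathcal K$, put
$$J_\lambda=\frac{(2\pi)^{(d-1)/2}\sqrt{\det\Gamma_\lambda}}{\sigma_\lambda},\qquad \varpi(d\lambda)=\frac{dS(\mathsf v_\lambda)}{|\lambda|J_\lambda}.$$

**Theorem 2 (extremal process).** Let $a_n:\Sigma\to[-\sqrt n,\sqrt n]$ have Lipschitz constants $o(n)$. Suppose $n^{(d-4)/2}e^{a_n}\varpi\to\nu$ weakly. If $G=\mathbb Z^d$, suppose also that $\nu$ gives no mass to rational directions. Then
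$$\sum_{|u|=n}\delta_{(\lambda(Y_u),\;H(Y_u)-a_n(\lambda(Y_u)))}\ \Longrightarrow\ \sum_i\sum_{t\in\mathcal D^{(i)}}\delta_{(\lambda_i,\,h_i+t)}$$
on every set $\Sigma\times(-\infty,h_0]$. Here $(\lambda_i,h_i)$ is a Cox process of intensity $c_\lambda Z(\lambda)\nu(d\lambda)e^hdh$. Given this process, the $\mathcal D^{(i)}$ are independent copies of $\mathcal D_{\lambda_i}$.

The choice $a_n=-\frac{d-4}2\log n$, $\nu=\varpi$ is always allowed and describes the whole front. In contrast with dimension one, it gives convergence even for lattice walks.

**Corollary 3 (maximal displacement).** Let $G=\mathbb R^d$ and $0\in\operatorname{int}\mathcal K$. Let $\|\cdot\|$ be positively homogeneous, and positive and $C^2$ away from $0$, scaled so that $\max_{\mathcal K}\|\cdot\|=1$. Put $R_n=\max_{|u|=n}\|X_u\|$ and $\gamma(\lambda)=1-\|\mathsf v_\lambda\|$. Suppose that $s_n=O(\log n)$ and
$$n^{(d-4)/2}e^{-\Lambda(\lambda)(s_n+n\gamma(\lambda))}\varpi(d\lambda)\to\nu\quad\text{weakly}.\tag{1}$$
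Then, for every real $s$,
$$P(R_n\le n+s_n+s)\to E\exp\Big(-\int c_\lambda Z(\lambda)e^{-\Lambda(\lambda)s}\nu(d\lambda)\Big).$$
One can always choose $s_n=O(\log n)$ so that the measures in (1) have mass one. Then $R_n-n-s_n$ is tight conditionally on survival.

Laplace's method in (1) gives the following cases.

* **Radial symmetry.** Under the hypotheses of [BG], the quantities $|\lambda|$, $\Lambda$ and $c_\lambda$ are constant on $\Sigma$, and
$$P\Big(\max_{|u|=n}|X_u|\le\frac{\Lambda}{|\lambda|}n+\frac{d-4}{2|\lambda|}\log n+s\Big)\to E\exp\Big(-c_\lambda e^{-|\lambda|s}\int Z\,d\varpi\Big).$$
* **Isolated contact.** Suppose $\gamma$ has finitely many zeros, all nondegenerate, and let $\Lambda_*$ be the largest value of $\Lambda$ at them. Then $s_n=-\frac3{2\Lambda_*}\log n$ in every dimension. The limit is a randomly shifted Gumbel law.
* **The gauge of $\mathcal K$.** Here $\gamma=0$. For $d=4$ we get $s_n=0$ and $\nu=\varpi$. Otherwise let $\Lambda_*=\min_\Sigma\Lambda$ if $d>4$, and $\Lambda_*=\max_\Sigma\Lambda$ if $d<4$. If this value is attained only at nondegenerate critical points, the limit is a randomly shifted Gumbel law, with
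$$s_n=\frac{(d-4)\log n-(d-1)\log\log n}{2\Lambda_*}.$$

**Theorem 4 (local limits and first passage).** Assume $0\in\operatorname{int}\mathcal K$.

(a) Let $f:\mathbb X\to[0,1]$ be a.e. continuous, not a.e. zero, and supported in $\{(t,z):t\le0,|z|\le R\}$ for some $R$. There is a continuous positive function $\lambda\mapsto\operatorname{Cap}_\lambda(f)$ such that
$$E\prod_u(1-f(Y_u-y))\to E\exp\big(-\omega\operatorname{Cap}_\lambda(f)Z(\lambda)\big)$$
whenever $y=(n,x)\in\mathbb X$, $n\to\infty$, $\lambda(y)\to\lambda$ and $w(y)\to\omega\in(0,\infty)$.

(b) Let $\tau_x$ be the first generation with a particle within distance $1$ of $x\in G$. Write $x=T\mathsf v_{\lambda_x}$ with $T>0$ and $\lambda_x\in\Sigma$. There is a continuous positive function $k$ on $\Sigma$ such that
$$P(\tau_x>n)\to E\exp\big(-k(\lambda)Z(\lambda)e^{\Lambda(\lambda)s}\big)$$
whenever $T\to\infty$, $\lambda_x\to\lambda$, and the integers $n$ satisfy $n-T-\frac{d+2}{2\Lambda(\lambda_x)}\log T\to s$.

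Part (b) answers the question of [BZ] under (A1)–(A3). Their non-symmetric tightness theorem needs exponential moments only near the relevant point of $\Sigma$, whereas we assume them in all directions.

**Theorem 5 (Wiener test).** Let $A\subset\{n\ge1\}$ be any union of cells on which $w$ is bounded. Almost surely on survival, infinitely many $Y_u$ lie in $A$ if and only if $w(A)=\infty$.

For example, let $\psi_n\ge0$ be any sequence. On survival, $\min_{|u|=n}H(Y_u)\le-\frac{d-4}2\log n-\psi_n$ holds infinitely often if and only if $\sum e^{-\psi_n}=\infty$. Tests of this form for regular $\psi$ are due to Hu [Hu1] in dimension one and to [GMR] for BBM.

**Theorem 6 (sharp integrability).** Suppose $\sum_{|u|=1}e^{t|X_u|}$ has all moments for every $t$, as it does for binary BBM. Then almost surely $Z\in L^q(\varpi)$ for every $q<\frac{d-1}{d-2}$. For $d=2$ this means every finite $q$. Thus the threshold in [GMR] is sharp.

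**Method.** We count only the first particle of each cluster that meets the target. This reduces the problem to first moments and ballot estimates. First-visit decompositions are familiar from potential theory; see [Zhu] for critical branching walks. The use of a spine follows [A], and obtaining the constant from a Cauchy sequence follows [BDZ].

Constants $c,C$ depend only on the reproduction law and on any subscripts. All estimates are uniform in $\lambda\in\Sigma$. We put $\phi(k)=k^{1/10}$, which is increasing and subadditive.

## 2. Geometry and the spine

By (A2), $\Gamma_\lambda$ is positive definite. The function $\lambda\cdot\mathsf v_\lambda-\Lambda(\lambda)$ has gradient $\Gamma_\lambda\lambda$, so it has positive radial derivative. Hence $\Sigma$ is a smooth compact radial graph over the sphere. Consequently $H$ is Lipschitz, and $H(n,x)\le Cn-c|x|$ for $n\geq 0$.

Put $e_\lambda=(1,\mathsf v_\lambda)$. For $\lambda,\lambda'\in\Sigma$,
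$$V_{\lambda'}(e_\lambda)=\Lambda(\lambda')-\Lambda(\lambda)-(\lambda'-\lambda)\cdot\mathsf v_\lambda\asymp|\lambda-\lambda'|^2 .$$
Also $V_{\lambda'}(y)-V_\lambda(y)=nV_{\lambda'}(e_\lambda)-(\lambda'-\lambda)\cdot(x-n\mathsf v_\lambda)$. Therefore
$$V_\lambda(y)-C|x-n\mathsf v_\lambda|^2/n\le H(y)\le V_\lambda(y).\tag{2}$$

At $\lambda=\lambda(y)$, the vector $n\mathsf v_\lambda-x$ is normal to $\Sigma$, so it is a multiple of $\Gamma_\lambda\lambda$. Taking the scalar product with $\lambda$ gives
$$x=n\mathsf v_\lambda-H(y)\zeta_\lambda,\qquad \zeta_\lambda=\Gamma_\lambda\lambda/\sigma_\lambda^2 .\tag{3}$$
Thus $\partial\mathcal K=\{\mathsf v_\lambda\}$, with normal $\lambda$ at $\mathsf v_\lambda$. Since $\lambda\cdot\zeta_\lambda=1$, the pair $(\lambda(y),H(y)/n)$ is a smooth coordinate system for $x/n$ near $\partial\mathcal K$. Hence, when $|H(y)|+|z|\le cn$,
$$|\lambda(y+z)-\lambda(y)|\le C|z|/n,\qquad H(y+z)=H(y)+V_{\lambda(y)}(z)+O(|z|^2/n).\tag{4}$$
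In this region, with $h=H(n,x)$ and $dx$ Lebesgue measure,
$$w(n,x)\,dx=(1+O(|h|/n))\,n^{(d-4)/2}J_\lambda\,\varpi(d\lambda)\,e^hdh .\tag{5}$$

**The spine.** We use the standard many-to-one formula [BK, Shi]. If $\Phi$ is a nonnegative function of the first $n$ generations and of a particle in generation $n$, then
$$E\sum_{|u|=n}\Phi(u)=\hat E_\lambda\big[e^{V_\lambda(S_n)}\Phi(\xi_n)\big].\tag{6}$$
Here $(\xi_k)$ is a distinguished line of descent and $S_k=Y_{\xi_k}$. Each $\xi_k$ reproduces and selects $\xi_{k+1}$ according to the law given by (6) for $n=1$. Its other children start independent ordinary branching random walks.

The $k$-th *block* consists of the displacements of the children of $\xi_{k-1}$, the choice of $\xi_k$, and the subtrees of the other children. The blocks are i.i.d.

The set $\Sigma$ lies in the interior of a polytope contained in $\{\Lambda<\infty\}$. Hence, for small $c$ and each $r$,
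$$E\sum_{|u|=r}e^{-H(Y_u)+c|X_u|}<\infty .\tag{7}$$
So the laws under $\hat P_\lambda$ of $r$ generations, with their spine, are dominated by one finite measure. In particular $\kappa^r_\lambda(f)$ is bounded and continuous in $\lambda$, uniformly in $f$.

For a cell $Q$ with corner $y_Q=(n,z)$, put $\lambda_Q=\lambda(y_Q)$. By (6), a particle at $y$ has on average at most
$$Ce^{H(y_Q-y)}\le Ce^{H(y_Q)-H(y)}\tag{8}$$
descendants in $Q$. We count a particle among its own descendants. Since $H\le Cn-c|x|$, we get, for $h\ge0$,
$$E\#\{|u|=n:H(Y_u)\le-h\}+\int_{H(n,x)\le-h}e^{H(n,x)}dx\le Cn^de^{-h/2}.\tag{9}$$
Therefore the event
$$\Omega_K=\{H(Y_u)\ge-K-\phi(|u|)\text{ for all }u\}$$
satisfies $P(\Omega_K^c)\le Ce^{-K/2}$.

## 3. Ballot estimates

We drop $\lambda$ from $\hat P_\lambda$. The walks $W_k=V_\lambda(S_k)$ and $\Delta_k=S_k-ke_\lambda$ are centred, and their steps have uniformly bounded exponential moments. Given a horizon $n$, put $W'_j=W_{n-j}-W_n$ and $\Delta'_j=\Delta_{n-j}-\Delta_n$. For $a,b\ge0$ define
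$$\mathcal B_m(a)=\{W_k\ge-a-\phi(k),\ k\le m\},\qquad \mathcal B^0_m(a)=\{W_k\ge-a,\ k\le m\}.$$
Primes denote the same events for $W'$. Finally, put
$$\mathcal G_n(a,b)=\mathcal B_n(a)\cap\mathcal B_n'(b),\qquad \mathcal G^0_n(a,b)=\mathcal B^0_{n/2}(a)\cap\mathcal B^{0\prime}_{n/2}(b).$$

**Lemma 7.** There is $C_0$ such that, with $a^*=a+C_0(1+a)^{1/5}$,
$$\hat E[a+\phi(n)+W_n;\mathcal B_n(a)]\le a^*,\qquad \hat P(\mathcal B_n(a))\le C(1+a)n^{-1/2},$$
$$\hat E[W_n^+;\mathcal B_n^0(a)]\ge a-C(1+a)^2n^{-1/2}.$$
The same bounds hold for $W'$.

*Proof.* Fix a small $c>0$. Then $\hat Ee^{-cW_1}\ge1+c_0$ for some $c_0>0$. Let $U(x)=(x+A-e^{-cx})^+$.

The negative part of $z+A-e^{-cz}$ is at most $Ce^{-cz}1_{z\le-A'}$, where $A'\to\infty$ as $A\to\infty$. So, for large $A$ and all $x\ge0$, its mean at $z=x+W_1$ is at most $c_0e^{-cx}$. Hence $\hat EU(x+W_1)\le U(x)$ for $x\ge0$. The function $U$ is Lipschitz, and $x\le U(x)\le x+A$ for $x\ge0$.

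Put $h_n=\hat E[U(a+\phi(n)+W_n);\mathcal B_n(a)]$. Then
$$h_{n+1}\le h_n+C(n+1)^{-9/10}\hat P(\mathcal B_n(a)).$$
As in [DSW], positive association of increasing functions of the steps gives
$$c\sqrt n\,\hat P(\mathcal B_n(a))\le\hat E[W_n^+]\,\hat P(\mathcal B_n(a))\le\hat E[W_n^+;\mathcal B_n(a)]\le h_n .$$
Thus $h_{n+1}\le(1+Cn^{-7/5})h_n$, so $h_n\le C(1+a)$. This proves the second bound. Substituting it back gives the first:
$$h_n\le a+A+C\sum_{k\ge1}k^{-9/10}\min\{1,(1+a)k^{-1/2}\}\le a^* .$$
Optional stopping gives $\hat E[a+W_n;\mathcal B^0_n(a)]\ge a$, which implies the third. ∎

Let $I=\{0\}\times[0,\delta)^d$ for fixed $\delta$, or $I=\{0\}$ in the lattice case. Let $g_\lambda$ be the centred Gaussian density with covariance $\Gamma_\lambda$. For $y=(n,x)\in\mathbb X$, the local limit theorem ([St], or its classical lattice version) states that
$$n^{d/2}\hat P(S_n\in y+I)=|I|\,g_\lambda\big((x-n\mathsf v_\lambda)/\sqrt n\big)+o(1)\tag{10}$$
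uniformly in $x$. Its Fourier proof is also uniform in $\lambda$. Indeed, third moments are bounded and covariances are uniformly nondegenerate. By (A2) and compactness, the moduli of the characteristic functions are uniformly below $1$ on compact sets of nontrivial characters.

**Lemma 8.** For any translate $Q$ of a cell and any $a,b,h\ge0$,
$$\hat P(\mathcal G_n(a,b),S_n\in Q)\le C(1+a)(1+b)(n+1)^{-p},\tag{11}$$
$$\hat P(\mathcal B_n(a),\,a+W_n\le h)\le C(1+a)(1+h+\phi(n))^2(n+1)^{-3/2}.\tag{12}$$

*Proof.* Split the steps into three nearly equal groups. For (11), apply Lemma 7 to the outer groups. Given those, apply (10) to the middle group.

On the event in (12), $W'$ stays above $-h-\phi(n)$, and $W_n$ lies in an interval of length $h+\phi(n)$. Argue in the same way, using the Berry–Esseen bound for the middle group. ∎

**Lemma 9.** Uniformly for bounded $a,b\geq 0$ and $y=(n,x)\in\mathbb X$ with $|x-n\mathsf v_\lambda|\le n^{1/4}$,
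$$n^p\hat P(\mathcal G_n(a,b),S_n\in y+I)\le\beta_\lambda a^*b^*|I|+o(1),$$
$$n^p\hat P(\mathcal G^0_n(a,b),S_n\in y+I)\ge\beta_\lambda ab|I|-o(1).$$

*Proof.* We first claim that, uniformly in all $x$ and all real $\alpha$,
$$n^{d/2}\hat P\big(S_n\in y+I,\min_{k\le n}W_k\ge-\alpha\big)=|I|\,g_\lambda\Big(\frac{x-n\mathsf v_\lambda}{\sqrt n}\Big)\Big(1-e^{-2\alpha^+(\alpha+V_\lambda(y))^+/(\sigma_\lambda^2n)}\Big)+o(1).\tag{13}$$
It suffices to consider subsequences along which $\lambda$, $\alpha/\sqrt n$ and $(x-n\mathsf v_\lambda)/\sqrt n$ converge, possibly to infinity. If the last limit is infinite, both sides tend to zero by (10).

Otherwise, condition on $S_n\in y+I$. By (10), the density of the first $3n/4$ steps relative to their unconditioned law converges uniformly to the corresponding density for a Brownian bridge. The same holds for the reversed walk. By Donsker's theorem, the conditioned, rescaled walk therefore converges to a Brownian bridge. The reflection principle gives (13).

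Now fix a small $\eta>0$, put $m=\lfloor\eta n\rfloor$, and condition on the first and last $m$ steps. Write
$$s=W_m^+/\sqrt n,\qquad t=(W_m')^+/\sqrt n,\qquad D=(|\Delta_m|+|\Delta'_m|)/\sqrt n .$$
Note that $|W_n|\le Cn^{1/4}$ when $S_n\in y+I$. For the upper bound, keep the conditions $\mathcal B_m(a)$ and $\mathcal B_m'(b)$, and require $W_k\ge-C'n^{1/4}$ for $m\le k\le n-m$. For the lower bound, impose $\mathcal B^0_m(a)$ and $\mathcal B^{0\prime}_m(b)$, and require $W_k\ge C'n^{1/4}$ in that range. In both cases, (13) shows that the middle part has conditional probability
$$n^{-d/2}\big[\beta_\lambda|I|\,st\,(1+O(\eta+D^2))+o(1)\big].$$

The end conditions have joint probability $O(1/(\eta n))$, so the $o(1)$ term contributes $o(n^{-p})$. Lemma 7 gives the stated bounds for the term $st$.

To handle $D^2$, let $T$ be the first time at which $W_k<-a-\phi(k)$. The Burkholder–Rosenthal inequality and Lemma 7 give
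$$\hat E[|\Delta_m|^3;T>m]\le\hat E|\Delta_{m\wedge T}|^3\le C\hat E(m\wedge T)^{3/2}\le C(1+a)m .$$
The same holds at the other end. So $stD^2$ has expectation $O(\eta/n)$ on the end conditions. Let $n\to\infty$ and then $\eta\to0$. ∎

**Lemma 10.** Let $\mu$ be a finite deterministic measure on $\Sigma$, and put $q_v=\int V_\lambda(Y_v)^+e^{-V_\lambda(Y_v)}\mu(d\lambda)$. Then $\int Z\,d\mu<\infty$ almost surely. As $\ell\to\infty$,
$$\prod_{|v|=\ell}(1-q_v)^+\to\exp\Big(-\int Z\,d\mu\Big)\quad\text{in probability}.$$

*Proof.* By (6) and Lemma 7, $E[Z_\ell(\lambda);\Omega_K]\le C(1+K)$. Consider the contribution to this mean of paths that go below $-B$. By (12), the Markov property and Lemma 7, it is at most
$$C_K\sum_{k\ge 1:\,K+\phi(k)>B}\phi(k)^3k^{-3/2},$$
which tends to $0$ as $B\to\infty$. By (F1), $Z_\ell(\lambda)1_{\Omega_K}$ is therefore uniformly integrable and converges in $L^1$.

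Integrate over $\lambda$ by dominated convergence, and let $K\to\infty$. This gives $\sum_vq_v\to\int Z\,d\mu<\infty$ in probability. Also $\max_vq_v\to0$ almost surely, by (F1), Fubini's theorem and bounded convergence. ∎

## 4. Proof of Theorem 1

Write $f=f_N$, and let $\theta\le1$ be an upper bound for all the $f_N$. Given the branching random walk, mark each $u$ independently with probability $f(Y_u)$. The product in (b) is the conditional probability that no particle is marked.

Call a cell $Q$ at time $n$ a *front cell* if $|H(y_Q)|\le\log^2n$. For large $N$, no cell of $A_N$ has $H(y_Q)>\log^2n$, because $w(A_N)\le L$. By (9), the cells of $A_N$ with $H(y_Q)<-\log^2 n$ have total weight $o(1)$ and are visited with probability $o(1)$.

Sums over $Q$ below run over the front cells of $A_N$. When working with $Q$, we write $n$ for its time and take $\lambda=\lambda_Q$. By (3), $|y_Q-ne_\lambda|\le C\log^2n$.

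Fix $K\ge1$ and integers $\ell,r\ge1$.

* A particle in such a cell is *good* if its ancestral path satisfies $\mathcal G_n(K,K)$.
* A marked particle $u$ of generation $n$ is an *$r$-leader* if no marked descendant of $u_{n-r}$ precedes it.

By (6) and (11), the mean number of good particles in $Q$ is at most $C_Kw(Q)$.

Under $\hat P$, define
$$\Pi_j(y)=f(y)\prod_{u'}\big(1-f(y+Y_{u'}-S_n)\big),$$
where $u'$ runs over the descendants of $\xi_{n-j}$ that precede $\xi_n$. This depends only on the last $j$ blocks, and it decreases in $j$. Put
$$m_Q^{K,r}=\beta_\lambda n^{-p}\int_Qe^{V_\lambda(y)}\hat E\big[(W_r')^+\Pi_r(y);\mathcal B_r'(K)\big]dy .$$
Define $m_Q^r$ in the same way, without the event $\mathcal B'_r(K)$. By (4), (6) and (7),
$$\sum_Qm_Q^r\delta_{\lambda_Q}\to\mu^r\quad\text{weakly}.\tag{14}$$

### 4.1 The backward barrier costs little

**Lemma 11.** Let $Q$ be any cell at a time $n\ge1$, and let $\lambda=\lambda_Q$. The probability that $Q$ contains a particle whose path satisfies $\mathcal B_n(K)$ but not $\mathcal B'_n(K)$ is at most $CKe^{-K/2}w(Q)$. Moreover, for $n\ge r$,
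$$0\le m^r_Q-m_Q^{K,r}\le Ce^{-K/2}w(Q).$$

*Proof.* Let $\rho(z)$ be the probability that a particle at $z$ has a descendant in $Q$. For a cell $Q'$ at time $n-j$, with $j\ge1$, put
$$\rho_h(Q')=\sup\{e^{V_\lambda(z-y_Q)}\rho(z):z\in Q',\ V_\lambda(z-y_Q)\le-h\},$$
where $\sup\emptyset=0$. This is at most $e^{-h}$. By (6), it is also at most $C\hat P(S_j\in Q-Q')$. Take the geometric mean of these bounds and use $\hat P(|S_j|\ge t)\le e^{Cj-ct}$. We obtain
$$\sum_{Q'}\rho_h(Q')\le Cj^de^{-h/2}.\tag{15}$$

Given a particle $u$ as in the statement, take the largest $j$ with $W'_j<-K-\phi(j)$, and put $v=u_{n-j}$. By subadditivity of $\phi$, the path of $v$ satisfies $\mathcal G_{n-j}(K,0)$. Also $V_\lambda(Y_v-y_Q)\le C-K-\phi(j)$.

Count such particles $v$ that have a descendant in $Q$. By (6), (11) and (15), their mean number is at most
$$CKe^{H(y_Q)}\sum_{j=1}^n(n-j+1)^{-p}j^de^{-(K+\phi(j))/2}\le CKe^{-K/2}w(Q).$$
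Here we used $n\le j(n-j+1)$.

For the second statement, substituting $y=z+Y_u$ gives
$$\int_Q\hat E[\Pi_j(y);W_j'\le-h]\,dy=\int dz\;E\sum_{\substack{|u|=j,\ z+Y_u\in Q\\ V_\lambda(Y_u)\ge h}}e^{-V_\lambda(Y_u)}f(z+Y_u)\prod_{u'\prec u}(1-f(z+Y_{u'})).$$
The factors $f\prod(1-f)$ are probabilities of being the first marked particle, so they sum to at most $1$. The sum is empty unless $Q$ is visited. By (15), the expression is therefore at most $Cj^de^{-h/2}$.

Off $\mathcal B_r'(K)$, choose $j\le r$ minimising $W'_j+\phi(j)$. Then:

* $W'_j<-K-\phi(j)$;
* $W'_{j+i}-W'_j\ge-\phi(i)$ for $i\le r-j$;
* $(W'_r)^+\Pi_r\le(W_r'-W_j')^+\Pi_j$.

By independence and Lemma 7, the remaining $r-j$ blocks contribute a bounded factor. Apply the preceding bound with $h=K+\phi(j)$ and sum over $j$. ∎

### 4.2 The mean number of leaders

Let $\mathcal F_\ell$ be generated by the first $\ell$ generations. For $|v|=\ell$, let $\mathcal N^r_{v,Q}$ count the good $r$-leaders in $Q$ that descend from $v$. Put
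$$z_{v,Q}=V_\lambda(Y_v)^+e^{-V_\lambda(Y_v)}1\{\text{the path of $v$ satisfies }\mathcal B_\ell(K)\}.$$
By Lemma 7, $E\sum_vz_{v,Q}\le CK$. For large $\ell$, this mean is also at least $1/2$.

**Lemma 12.**
$$\limsup_N\sum_QE\sum_{|v|=\ell}\Big|E[\mathcal N^r_{v,Q}\mid\mathcal F_\ell]-z_{v,Q}m_Q^{K,r}\Big|\le C_K\theta L(\ell^{-2/5}+r^{-2/5}).$$

*Proof.* Apply (6) in the subtree of $v$. Split the spine into a middle part of $n'=n-\ell-r$ steps and the last $r$ blocks. Only initial paths satisfying $\mathcal B_\ell(K)$ and final blocks satisfying $\mathcal B'_r(K)$ contribute. For these, put
$$a=K+\phi(\ell)+V_\lambda(Y_v)\ge0,\qquad b=K+\phi(r)+W_r'\ge0 .$$

We first restrict to $|Y_v|\le R$. We also require that $\xi_{n-r}$ has at most $R$ descendants up to generation $n$, with positions $z_i$ relative to $S_n$ satisfying $|z_i|\le R$. By (7) and (11), the discarded part of either term has mean at most $\epsilon(R)w(Q)$. Here $\epsilon(R)\to0$ as $R\to\infty$, for fixed $K,\ell,r$.

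If the whole path is good, then the middle part satisfies $\mathcal G_{n'}(a,b)$, by subadditivity. Conversely, suppose the middle part satisfies $\mathcal G^0_{n'}(a,b)$ and the path ends in $Q$. Then each barrier holds on its own half of the path. For large $N$ it holds on the other half too, because $|W_n|\le\log^2n+C=o(\phi(n))$. So the path is good.

Given $v$ and the final blocks, we must integrate $e^{V_\lambda(y)}\Pi_r(y)$ over the endpoint $y\in Q$ of a good path. Split $Q$ into boxes of side $\delta$ and apply Lemma 9 to each. The integral lies between
$$ab\,\beta_\lambda n^{-p}\int_Qe^{V_\lambda}\Pi_r\qquad\text{and}\qquad a^*b^*\beta_\lambda n^{-p}\int_Qe^{V_\lambda}\Pi_r ,$$
up to an error $o(1)w(Q)$. If $G=\mathbb R^d$, there is a further error of at most
$$C_{R,K,\ell,r}\int_Qw(y)\Big(\delta+\sum_i\operatorname{osc}_{\delta\sqrt d}f(y+z_i)\Big)dy .$$
By (7), we may integrate the $z_i$ against a finite measure independent of $Q$, and so sum over $Q$ first. Since $w(y)\le C_Rw(y+z_i)$, admissibility makes the total error vanish as $N\to\infty$ and then $\delta\to0$.

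Replacing $ab$ by $V_\lambda(Y_v)^+(W_r')^+$, which is no larger, produces $z_{v,Q}m_Q^{K,r}$. After letting $R\to\infty$, the remaining error for $Q$ is thus at most
$$C\theta w(Q)\Big(\hat E[a^*;\mathcal B_\ell(K)]\,\hat E[b^*;\mathcal B'_r(K)]-\hat E[W_\ell^+;\mathcal B_\ell(K)]\,\hat E[(W'_r)^+;\mathcal B'_r(K)]\Big).$$
Here $a=K+\phi(\ell)+W_\ell$, and all four expectations are at most $C_K$. We have $0\le a^*-W_\ell^+\le K+\phi(\ell)+C_0(1+a)^{1/5}$. Lemma 7 and Hölder's inequality give
$$\hat E[a^*-W_\ell^+;\mathcal B_\ell(K)]\le C_K\ell^{-2/5}.$$
The same bound holds at the other end, with $r$ in place of $\ell$. ∎

### 4.3 Branching at intermediate times

Write $u\wedge u'$ for the most recent common ancestor of $u$ and $u'$. A good particle $u$ of generation $n$ is

* *early-crowded* if some good $u'\prec u$ has $\ell\le|u\wedge u'|\le n/2$;
* *late-crowded* if some $u'\prec u$ with $Y_{u'}\in A_N$ has $n/2\le|u\wedge u'|<n-r$.

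These notions do not involve the marks.

**Lemma 13.** For large $N$, the mean number of early-crowded particles is at most $C_K(L+L^2)\ell^{-1/14}$. The mean number of late-crowded particles is at most $C_KLr^{-1/14}$.

*Proof.* Apply (6) in each cell $Q$. Call $k\in[\ell,n/2]$ *typical* if:

* $W_k\ge k^{1/7}$;
* $|\Delta_k|\le k^{11/20}$;
* $\xi_k$ has at most $e^{\phi(k)}$ children, all with displacements of size at most $\phi(k)$.

If an event $F$ depends on the first $i\le2n/3$ blocks, the Markov property and (11) give
$$\hat P(F,\mathcal G_n(K,K),S_n\in Q)\le C_Kn^{-p}\hat E[1+\phi(i)+|W_i|;F\cap\mathcal B_i(K)].$$
For failure of the first condition, (12) bounds the last expectation by $C_Kk^{3/7-3/2}=C_Kk^{-15/14}$. The second condition fails with probability at most $Ce^{-c\phi(k)}$, by a Chernoff bound. So does the third, by (A3) and the inequalities of Hölder and Markov. For these two, apply Cauchy–Schwarz to the expectation.

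Thus good particles with an atypical $k$ have mean number at most $C_KL\ell^{-1/14}$. Define typicality of $j\in(r,n/2]$ in the same way, using $W_j'$, $\Delta_j'$ and the children of $\xi_{n-j}$. The corresponding bound is $C_KLr^{-1/14}$.

Now condition on the spine and its children, and suppose that all relevant times are typical.

*Early crowding.* Let $z$ be the position of $\xi_k$ or of one of its children. By (2), $H(z)\ge k^{1/7}-C\phi(k)$. Let $Q'\subset A_N$ be a front cell at time $n'$, and put $\lambda'=\lambda_{Q'}$.

If $n'\ge2(k+1)$, then by (6) and (11) a non-spine child at $z$ has on average at most
$$C_K(1+\phi(k)+|V_{\lambda'}(z)|)\,e^{-V_{\lambda'}(z)}w(Q')$$
good descendants in $Q'$. If $n'<2(k+1)$, then (8) gives the bound $Ck^pe^{-H(z)}w(Q')$. This second bound also covers the possibility $u'=\xi_k$.

Both bounds are at most $C_Kk^pe^{-H(z)/2}w(Q')$. Summing over $Q'$, the children and $k$, the conditional probability of early crowding is at most
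$$C_KL\sum_{k\ge\ell}k^pe^{C\phi(k)-k^{1/7}/2}\le C_KL\ell^{-1/14}.$$
Multiply by $C_Kw(Q)$ and sum over $Q$.

*Late crowding.* Let $z$ be the position of $\xi_{n-j}$ or of one of its children. Then $|z-y_Q|\le Cj$. Since $|\Delta_{n-j}|\le C\log^2n+j^{11/20}$ and $j\le n/2$, inequality (2) gives
$$H(z)\ge H(y_Q)+j^{1/7}-C\phi(j).$$
By (8) and the bound $H(i,x)\le Ci-c|x|$, a descendant moves farther than $C_1j$ within $j$ generations with probability at most $Ce^{-j}$, for a suitable $C_1$.

For a cell $Q'$ at a time at most $n$, (8) bounds the mean number of descendants in $Q'$ by
$$Ce^{C\phi(j)-j^{1/7}}\,w(Q')/w(Q).$$
This again covers $u'=\xi_{n-j}$. So the conditional probability of late crowding is at most
$$\sum_{j>r}Ce^{C\phi(j)}\Big(e^{-j}+e^{-j^{1/7}}\sum_{Q'\subset A_N,\ |y_{Q'}-y_Q|\le Cj}\frac{w(Q')}{w(Q)}\Big).$$
Multiply by $C_Kw(Q)$, sum over $Q$, and exchange the sums over $Q$ and $Q'$. For each $j$, a cell $Q'$ is counted at most $Cj^{d+1}$ times. The total is at most $C_KLr^{-1/14}$. ∎

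### 4.4 Conclusion

**Part (a).** Let $r'>r$. For large $N$, a good $r$-leader that is not an $r'$-leader is marked and late-crowded. The mean number of such particles is at most $C_K\theta Lr^{-1/14}$.

Apply Lemma 12 for $r$ and for $r'$, use $E\sum_vz_{v,Q}\ge1/2$, and let $\ell\to\infty$. We get
$$\limsup_N\sum_Q|m_Q^{K,r}-m_Q^{K,r'}|\le C_K\theta Lr^{-1/14}.\tag{16}$$
With Lemma 11 and (14), this gives
$$\|\mu^r-\mu^{r'}\|_{TV}\le L\inf_{K\geq 1}\big(C_Kr^{-1/14}+Ce^{-K/2}\big),$$
which proves (a).

**Part (b).** Put $\mathcal N_v=\sum_Q\mathcal N^r_{v,Q}$. If any particle is marked, then the first marked particle is an $r$-leader. On $\Omega_K$, every path satisfies the forward barrier. So, by Lemma 11, the events "no particle is marked" and "all $\mathcal N_v$ vanish" differ by probability at most $C(1+L)Ke^{-K/2}+o(1)$.

Given $\mathcal F_\ell$, the $\mathcal N_v$ are independent. Put $p_v=P(\mathcal N_v\ge1\mid\mathcal F_\ell)$. Every good $r$-leader descending from $v$, except the first, is early-crowded or late-crowded. Lemma 13 gives
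$$E\sum_v\big|E[\mathcal N_v\mid\mathcal F_\ell]-p_v\big|\le C_K(L+L^2)(\ell^{-1/14}+r^{-1/14}).$$

By Lemmas 12 and 11, we may replace $E[\mathcal N_v\mid\mathcal F_\ell]$ by $\sum_Qz_{v,Q}m_Q^r$. The change from $m_Q^{K,r}$ to $m_Q^r$ costs at most $CKe^{-K/2}L$ in total mean. On $\Omega_K$, the indicators in $z_{v,Q}$ equal $1$, and (14) gives
$$\sum_Qz_{v,Q}m_Q^r\to\int V_\lambda(Y_v)^+e^{-V_\lambda(Y_v)}\mu^r(d\lambda).$$
Replacing $\mu^r$ by $\mu$ costs at most $CK\epsilon_rL$ in total mean on $\Omega_K$, and yields the numbers $q_v$ of Lemma 10.

Now use $|\prod(1-p_v)-\prod(1-q_v)^+|\le\sum|p_v-q_v|$. For $F\in\mathcal F_\ell$ we obtain
$$\limsup_N\Big|P(F,\text{no mark})-E\Big[\prod_{|v|=\ell}(1-q_v)^+;F\Big]\Big|\le C(1+L)Ke^{-K/2}+C_K(L+L^2)(\ell^{-1/14}+r^{-1/14}+\epsilon_r).$$
Let $r$, then $\ell$, then $K$ tend to infinity. Lemma 10 gives (b) for $F\in\bigcup_\ell\mathcal F_\ell$. The general case follows by approximation.

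**Part (c).** Consider the thinned targets $\theta f_N$, along a subsequence with limit measure $\mu_\theta$. Take $K=1$.

By Lemma 7, $\hat E[(W_r')^+;\mathcal B_r'(1)]\ge1/2$ for large $r$. Every factor $1-\theta f_N$ in $\Pi_r$ is at least $1-\theta$. By (7) and dominated convergence, there is therefore $\theta(r)>0$ such that, for $\theta=\theta(r)$ and large $N$,
$$\sum_Qm_Q^{1,r}\ge c\,\theta\eta L .$$
Here $c$ does not depend on $r$. Since $m_Q^{r'}\ge m_Q^{1,r'}$, estimate (16) gives $\mu_\theta(\Sigma)\ge\theta L(c\eta-Cr^{-1/14})$. Choosing $r$ in terms of $\eta$ yields $\mu_\theta(\Sigma)\ge c_\eta L$.

Both $\mu$ and $\mu_\theta$ are carried by $\lambda_0$. Thinning increases the probability of no mark, so (b) gives
$$Ee^{-\mu(\Sigma)Z(\lambda_0)}\le Ee^{-\mu_\theta(\Sigma)Z(\lambda_0)}.$$
Since $P(Z(\lambda_0)>0)>0$, it follows that $\mu(\Sigma)\ge\mu_\theta(\Sigma)$. ∎

## 5. The extremal process and the maximum

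### Proof of Theorem 2

Put $F_n(x)=H(n,x)-a_n(\lambda(n,x))$. By (4) and the Lipschitz assumption,
$$F_n(x+z)=F_n(x)-\lambda(n,x)\cdot z+o(1),\tag{17}$$
uniformly for bounded $z$ and bounded $F_n(x)$.

*Step 1: the weight.* Let $\chi_n$ be the image of $w(n,x)\,dx$ under $x\mapsto(\lambda(n,x),F_n(x))$. We claim that $\chi_n\to J_\lambda\nu(d\lambda)e^hdh$ weakly on every set $\Sigma\times(-\infty,h_0]$. For $G=\mathbb R^d$, this follows from (5) and (9).

For $G=\mathbb Z^d$, comparing sums with integrals shows that the $\chi_n$ are bounded and tight on these sets. Let $e^h\chi$ be a subsequential limit, and put $T_z(\lambda,h)=(\lambda,h-\lambda\cdot z)$. By (4) and (17), $\chi$ is invariant under $T_z$ for $z\in\mathbb Z^d$. Lebesgue measure is the average of the translates of counting measure, so
$$\int_{[0,1)^d}(T_z)_*\chi\,dz=J_\lambda\nu(d\lambda)\,dh .$$
In particular, $\chi$ gives no mass to rational directions. In every other direction, $\lambda\cdot\mathbb Z^d$ is dense in $\mathbb R$. So almost every fibre of $\chi$ is a multiple of Lebesgue measure. Thus $\chi$ is invariant under every $T_z$ and equals the displayed average.

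*Step 2: applying Theorem 1.* Let $g:\mathbb R\to[0,1]$ be continuous and vanish near $+\infty$. Put
$$g^{\lambda,h}(t,z)=1_{t=0}\,g(h-\lambda\cdot z),\qquad C^r_\lambda(g)=J_\lambda\int\kappa^r_\lambda(g^{\lambda,h})e^hdh .$$
Now let $g_\lambda(h)\in[0,1]$ be jointly continuous and vanish for $h\ge h_0$. Take
$$f_n(t,x)=1_{t=n}\,g_{\lambda(n,x)}(F_n(x)).$$
By Step 1 and (17), this sequence is admissible. By (7), (17) and dominated convergence, $\mu_n^r\to C_\lambda^r(g_\lambda)\nu(d\lambda)$.

*Step 3: identifying the limit.* Fix $\lambda_0$, irrational in the lattice case. Apply Step 2 with
$$a_n(\lambda)=\max\{\tfrac32\log n-nV_{\lambda_0}(e_\lambda),\,-2\log^2n\}.$$
Its Lipschitz constant is $O(\sqrt n\log n)$. Near $\lambda_0$,
$$V_{\lambda_0}(e_\lambda)\sim\tfrac12(\mathsf v_\lambda-\mathsf v_{\lambda_0})\cdot\Gamma_{\lambda_0}^{-1}(\mathsf v_\lambda-\mathsf v_{\lambda_0}).$$
Also $\int_{\lambda^\perp}e^{-z\cdot\Gamma_\lambda^{-1}z/2}dS(z)=|\lambda|J_\lambda$. Laplace's method therefore gives $\nu=\delta_{\lambda_0}$.

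The mass of these targets is at most $Ce^{h_0}$. By Theorem 1(a), $C^r_{\lambda_0}(g)$ converges to a limit $C_{\lambda_0}(g)$. The convergence is uniform in $\lambda_0$ and in $g$ vanishing on $[h_0,\infty)$.

By (9), we may ignore particles with $H<-\log^2n$. Since $\zeta_\lambda$ is normal to $\Sigma$, (3) gives
$$V_{\lambda_0}(y)=H(y)+nV_{\lambda_0}(e_{\lambda(y)})+O\big(|H(y)|\,|\lambda(y)-\lambda_0|^2\big).$$
So, in the remaining region, $F_n$ and $V_{\lambda_0}-\frac32\log n$ differ by $o(1)$ wherever either is bounded above.

We can thus compare Theorem 1(b) with (F2). The map $t\mapsto Ee^{-tZ(\lambda_0)}$ is strictly decreasing, so
$$C_{\lambda_0}(g)=c_{\lambda_0}\int E\Big[1-\prod_{t\in\mathcal D_{\lambda_0}}(1-g(h+t))\Big]e^hdh .$$
This identity also shows that $c_\lambda$ is bounded, and that $c_\lambda$ and the law of $\mathcal D_\lambda$ depend measurably on $\lambda$.

For general $a_n$, we now have $\mu=C_\lambda(g_\lambda)\nu(d\lambda)$. Theorem 1(b) gives convergence of the generating functionals to that of the stated decorated Cox process. ∎

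### Proof of Corollary 3

Since $0\in\operatorname{int}\mathcal K$, we have $\Lambda>0$ on $\Sigma$. Since $\gamma\ge0$ is $C^2$, we have $|\nabla\gamma|\le C\sqrt\gamma$. Therefore
$$a_n=\max\{-\Lambda\,(s_n+n\gamma),\,-2\log^2n\}$$
has Lipschitz constant $O(\sqrt n\log n)$, and Theorem 2 applies.

Again we ignore points with $h=H(n,x)<-\log^2n$. Suppose that either $F_n(x)$ or $n+s_n-\|x\|$ is bounded above. Then $h\le C\log n$. In the second case, this is because for $h>0$ the ball of radius $ch$ around $x$ lies in $n\mathcal K$. By (3), with $\lambda=\lambda(n,x)$,
$$\|x\|=n-n\gamma(\lambda)-h\,\zeta_\lambda\cdot(\nabla\|\cdot\|)(\mathsf v_\lambda)+O(h^2/n).$$
In either case, $\gamma(\lambda)\le Cn^{-1}\log^2n$.

The component of $(\nabla\|\cdot\|)(\mathsf v_\lambda)$ tangent to $\partial\mathcal K$ is $O(\sqrt\gamma)$. By Euler's identity, this gradient is therefore $\lambda/\Lambda(\lambda)+O(\sqrt\gamma)$. It follows that
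$$\|x\|-n-s_n=-F_n(x)/\Lambda(\lambda)+o(1).$$
The limit law follows from Theorem 2, because each decoration has least point $0$.

The total mass in (1) is continuous and decreasing in $s_n$. For large $C$, it tends to $0$ when $s_n=C\log n$, and to $\infty$ when $s_n=-C\log n$. So it can be made equal to one. Then every subsequence has a further subsequence along which (1) holds with $\nu$ a probability measure. On survival, $0<\int c_\lambda Z\,d\nu<\infty$ almost surely. Tightness follows. ∎

## 6. Proofs of Theorems 4–6

### Proof of Theorem 4

(a) We have $H(y+z)\le H(y)+V_{\lambda(y)}(z)$, and $\Lambda\ge c>0$ on $\Sigma$. By (8), the part of the target before time $n/2$ is visited with probability $O(n^pe^{-cn})$. We discard that part.

On the rest, $w(y+z)\le Ce^{-c|t|}$, where $t$ is the time coordinate of $z$. By (4), $w(y+z)\to\omega e^{V_\lambda(z)}$ and $\lambda(y+z)\to\lambda$. Dominated convergence shows that the targets are admissible, and that
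$$\mu^r=\omega\Big(\int e^{V_\lambda(z)}\kappa_\lambda^r(f(z+\cdot))\,dz\Big)\delta_\lambda .$$
The integral is continuous in $\lambda$. The mass of the targets is at most $C_f\,\omega$, and every $\lambda\in\Sigma$ arises from some sequence $y$. By Theorem 1(a), the integral converges uniformly in $\lambda$ as $r\to\infty$. Call its limit $\operatorname{Cap}_\lambda(f)$. It is positive by Theorem 1(c), and Theorem 1(b) gives the convergence.

(b) Take $f(t,z)=1\{t\le0,|z|\le1\}$ and $y=(n,x)$. Then $V_{\lambda_x}(y)=(n-T)\Lambda(\lambda_x)$ and $|x-n\mathsf v_{\lambda_x}|=O(\log n)$. By (2) and (3), $w(y)\to e^{\Lambda(\lambda)s}$ and $\lambda(y)\to\lambda$. Apply (a). ∎

### Proof of Theorem 5

By (11) and Lemma 11, every cell satisfies $P(Q\text{ is visited},\Omega_K)\le C_Kw(Q)$. If $w(A)<\infty$, the Borel–Cantelli lemma shows that only finitely many cells of $A$ are visited on each $\Omega_K$. Every generation is finite, so only finitely many particles lie in $A$.

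Suppose $w(A)=\infty$. Each time slice has finite weight. The non-front cells of $A$ have finite total weight, by (9) and the boundedness of $w$ on $A$. By compactness, there is $\lambda_0$ such that, for every neighbourhood of $\lambda_0$, the front cells of $A$ with $\lambda_Q$ in that neighbourhood have infinite total weight.

Fix a large $L$. Choose a finite union $A_N$ of front cells of $A$, at times at least $N$, with $|\lambda_Q-\lambda_0|\le1/N$ and $L/2\le w(A_N)\le L$. The functions $1_{A_N}$ are admissible. Let $\mathcal S$ be the survival event. Along a subsequence, Theorem 1(b) and (c) give
$$P(\mathcal S,\ A\text{ is visited finitely often})\le\lim P(\mathcal S,\ A_N\text{ is not visited})\le E[e^{-c_{1/2}LZ(\lambda_0)};\mathcal S].$$
The right side tends to $0$ as $L\to\infty$, by (F1). ∎

The example after Theorem 5 follows from (5) and (9), by bounding the target from inside and outside by unions of cells.

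### Proof of Theorem 6

Fix $\alpha>(d-2)/2$. By Theorem 5, the events
$$\Omega'_K=\{H(Y_u)\ge-K-\alpha\log(1+|u|)\text{ for all }u\}$$
increase to an event of probability one. Fix $K$, and choose $K'$ with $K+\alpha\log(1+k)\le K'+\phi(k)$ for all $k$. Fix $\lambda$ and write $V(u)=V_\lambda(Y_u)$.

On $\Omega'_K$, no path goes below $-x$ before generation $k_x=\lfloor e^{(x-K)/\alpha}\rfloor-1$. Count first crossings of $-x$ using (6). For large $x$, Lemma 7 gives
$$P\big(\Omega'_K,\ \inf_uV(u)<-x\big)\le e^{-x}\hat P(\mathcal B_{k_x}(K'))\le C_{K,\alpha}e^{-(1+1/(2\alpha))x}.\tag{18}$$

For $x\ge0$, put
$$U_n(x)=\sum_{|u|=n}(x+V(u))\,e^{-x-V(u)}\,1\{V(u_j)\ge-x,\ j\le n\}.$$
We claim that $EU_n(x)^k\le C_k(1+x)e^{-x}$ for every integer $k\ge1$, uniformly in $n$. For $k=1$ this follows from Lemma 7.

For $k\ge2$, expand the power and group the $k$-tuples by their most recent common ancestor $v$. Write $s=x+V(v)\geq 0$. If $|v|=n$, the contribution is $(se^{-s})^k\le C_ke^{-3s/2}$.

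Otherwise the tuple splits among $i\ge2$ children of $v$. Apply the induction hypothesis to each group, and use $(1+t)e^{-t}\le Ce^{-3t/4}$ for $t\ge0$. The conditional mean contribution is at most
$$C_k\sum_{i=2}^ke^{-3is/4}E\Big(\sum_{|u|=1}e^{-3V(u)/4}\Big)^i\le C_ke^{-3s/2}.$$
By (6) and (12),
$$EU_n(x)^k\le C_ke^{-x}\sum_{j\ge0}\hat E\big[e^{-(x+W_j)/2};\mathcal B^0_j(x)\big]\le C_k(1+x)e^{-x}.$$
This proves the claim.

On $\{\inf_u V(u)\ge-x\}$ we have $Z_n(\lambda)\le e^xU_n(x)$. Fatou's lemma, Markov's inequality and (18) give
$$P(\Omega'_K,\,Z(\lambda)>t)\le C_{K,\alpha}e^{-(1+1/(2\alpha))x}+C_kt^{-k}e^{kx}.$$
Take $x=(1-\epsilon)\log t$, with $\epsilon$ small and then $k$ large. This shows that $\sup_\lambda E[Z(\lambda)^q;\Omega_K']<\infty$ for $0<q<1+1/(2\alpha)$. Integrate over $\lambda$, let $K\to\infty$, and then let $\alpha\downarrow(d-2)/2$. ∎

## References

[A] E. Aïdékon, Convergence in law of the minimum of a branching random walk, *Ann. Probab.* 41 (2013).

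[BCMZ] J. Blanchet, W. Cai, S. Mohanty, Z. Zhang, On the first passage times of branching random walks in $\mathbb R^d$, arXiv:2404.09064.

[BDZ] M. Bramson, J. Ding, O. Zeitouni, Convergence in law of the maximum of nonlattice branching random walk, *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[BG] V. Bezborodov, N. Gantert, The maximal displacement of radially symmetric branching random walk in $\mathbb R^d$, arXiv:2309.14738.

[Bi] J. D. Biggins, The asymptotic shape of the branching random walk, *Adv. Appl. Probab.* 10 (1978).

[BK] J. D. Biggins, A. E. Kyprianou, Measure change in multitype branching, *Adv. Appl. Probab.* 36 (2004).

[BKLMZ] J. Berestycki, Y. H. Kim, E. Lubetzky, B. Mallein, O. Zeitouni, The extremal point process of branching Brownian motion in $\mathbb R^d$, *Ann. Probab.* 52 (2024).

[BZ] J. Blanchet, Z. Zhang, Tightness analysis of first passage times of $d$-dimensional branching random walk, arXiv:2410.02635.

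[DSW] D. Denisov, A. Sakhanenko, V. Wachtel, First-passage times for random walks with nonidentically distributed increments, *Ann. Probab.* 46 (2018).

[GMR] C. Graham, L. Mytnik, L. Ryzhik, Persistent anisotropy in multi-dimensional branching Brownian motion, arXiv:2608.20537.

[Hu1] Yueyun Hu, The almost sure limits of the minimal position and the additive martingale in a branching random walk, arXiv:1211.5309.

[Hu2] Yuanyang Hu, Bramson correction and convergence to the critical wave for Fisher–KPP equations on $\mathbb Z^d$, arXiv:2609.10143.

[KLZ] Y. H. Kim, E. Lubetzky, O. Zeitouni, The maximum of branching Brownian motion in $\mathbb R^d$, *Ann. Appl. Probab.* 33 (2023).

[Mad] T. Madaule, Convergence in law for the branching random walk seen from its tip, *J. Theoret. Probab.* 30 (2017).

[Mal] B. Mallein, Maximal displacement of $d$-dimensional branching Brownian motion, *Electron. Commun. Probab.* 20 (2015).

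[RRR] J.-M. Roquejoffre, L. Rossi, V. Roussier-Michon, Sharp large time behaviour in $N$-dimensional Fisher–KPP equations, *Discrete Contin. Dyn. Syst.* 39 (2019).

[SBM] R. Stasiński, J. Berestycki, B. Mallein, Derivative martingale of the branching Brownian motion in dimension $d\ge1$, *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021).

[Sha] B. Shabani, Logarithmic Bramson correction for multi-dimensional periodic Fisher–KPP equations, arXiv:1910.08178.

[Shi] Z. Shi, *Branching Random Walks*, Lecture Notes in Mathematics 2151, Springer, 2015.

[St] C. Stone, A local limit theorem for nonlattice multi-dimensional distribution functions, *Ann. Math. Statist.* 36 (1965).

[Zhu] Q. Zhu, On the critical branching random walk II: Branching capacity and branching recurrence, arXiv:1612.00161.
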